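# Maxwell's bound holds for three point charges and fails for four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maxwell asserted in 1873 that the field of $k$ point charges has at most $(k-1)^2$ isolated equilibria. We prove this for $k=3$. The proof covers charges of arbitrary signs and every potential $r^{-p}$ with $p>0$, and it needs no nondegeneracy assumption. The best previous bound was six, for nondegenerate equilibria of positive charges. We also construct four positive charges whose Coulomb field has at least eleven equilibria, all nondegenerate. Hence four is the smallest number of charges for which Maxwell's bound fails.

## 1. Introduction

Given distinct points $a_i\in\mathbb R^d$, nonzero real charges $q_i$, and $p>0$, let
$$V(x)=\sum_i q_i\,|x-a_i|^{-p}.$$
An *equilibrium* is a critical point of $V$. It is *nondegenerate* if the Hessian $D^2V$ is invertible there. The Coulomb case is $d=3$, $p=1$. In that case Maxwell [11, §113] asserted the bound $(k-1)^2$ for $k$ charges. Gabrielov, Novikov and Shapiro [8] formulated this as a conjecture for configurations whose equilibria are all nondegenerate. Shapiro [13, Conjecture 1] states it for all configurations with finitely many equilibria.

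### Previous results

For **three charges** the conjectured bound is $4$.

- The bound $12$ for nondegenerate configurations was proved in [8].
- Tsai [14] proved the bound $4$ for nondegenerate configurations of three Coulomb charges of equal magnitude.
- Gabrielov, D. Novikov, T. Novikov and Shapiro [7] proved that three positive charges have at most $6$ nondegenerate equilibria, for every $p>0$. They noted that the bound $4$ is equivalent to there being at most one local minimum in the plane of the charges.

For **more charges**, Lee and Tsai [10] found four charges with nine equilibria, which is Maxwell's number. Arathoon, Ball and Kvalheim [1] disproved the general conjecture with five charges and at least $24$ equilibria. This left the cases $k=3$ and $k=4$ undecided. For upper bounds valid for all $k$, see [5, 6].

### New results

Below, the *index* of an isolated critical point in a plane is the Poincaré index of the gradient field.

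**Theorem 1.** *Let $p>0$ and $d\ge2$. Consider three nonzero charges of arbitrary signs at distinct points of $\mathbb R^d$.*

*(a) If the points are not collinear, there are at most four equilibria, and they lie in the plane $\Pi$ of the charges. More precisely, put $m=0$ if the total charge is nonzero and $m=1$ otherwise. The critical set of $V|_\Pi$ has one of the following forms:*

1. *$2-m$ points of index $-1$, at most one of which is degenerate;*
2. *$2-m$ nondegenerate saddles and one degenerate point of index $0$;*
3. *$3-m$ nondegenerate saddles and one nondegenerate local extremum.*

*(b) If the points are collinear, then either there are at most two equilibria, or $d\ge3$ and the equilibria form a single $(d-2)$-sphere.*

*(c) For every triangle and every choice of signs, there are charges with these signs that have exactly four equilibria, all nondegenerate.*

**Theorem 2.** *There are four positive charges in $\mathbb R^3$ whose Coulomb potential has finitely many equilibria, all nondegenerate, and at least eleven of them. The configuration can be taken arbitrarily close to four equal charges at the vertices of a regular tetrahedron.*

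We do not determine the exact maximum for four charges.

Theorem 1 rests on the following uniqueness theorem, which holds in every dimension.

**Theorem 3.** *Let $n\ge2$ and $p>n-2$. Place nonzero charges of arbitrary signs at $n+1$ affinely independent points of $\mathbb R^n$. Then at most one equilibrium has a semidefinite Hessian, and every local extremum of $V$ is nondegenerate.*

### Method

Our strategy resembles the one by which Chen, Long and Zhang [4] counted the critical points of heat kernels on flat tori. They first restrict the types that critical points can have, with a decisive role played by the sign of the fourth derivative of a reduced one-variable function. The Poincaré–Hopf theorem then gives the count. They compare different members of their family through a heat equation in the parameters. Our comparison uses monotonicity in the charges.

Our reduced function is a power mean of barycentric coordinates minus a quadratic. It is an inverse-power analogue of the free energy attached to the mean-shift map of a Gaussian mixture [3], which Okahara and Kobayashi [12] used to count modes. The main new fact is that its fourth derivative is negative along every line.

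For Theorem 2 we split a symmetric degenerate critical point by varying the parameters, as is done in [4] and [1]. The use of rescaled limits and the final transversality step follow [1].

### Notation

Put
$$r_i=|x-a_i|,\qquad u_i=\frac{x-a_i}{r_i},\qquad w_i=q_ir_i^{-p-2},\qquad \sigma=\sum_i w_i .$$
In $\mathbb R^n$, differentiation gives
$$\nabla V=-p\sum_i w_i(x-a_i),\qquad D^2V=p\Big((p+2)\sum_i w_iu_iu_i^T-\sigma I\Big),\qquad \Delta V=p(p+2-n)\sigma. \tag{1}$$

If the $a_i$ are affinely independent, then at every equilibrium
$$\sigma\ne0\qquad\text{and}\qquad x=\frac1\sigma\sum_i w_ia_i. \tag{2}$$
Indeed, $\sigma=0$ would give the affine dependence $\sum w_i=0$, $\sum w_ia_i=0$.

We call an equilibrium *semistable* if $D^2V\ge0$ there.

## 2. Positive charges on a simplex

In this section $a_0,\dots,a_n\in\mathbb R^n$ are fixed and affinely independent, $p>0$, and all charges are positive. We write $V_q$ for the potential with charge vector $q$. The relation $q\le q'$ is meant coordinatewise.

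Let $\Sigma$ be the open simplex with vertices $a_i$, and let $\lambda_i(y)$ be the barycentric coordinates of $y$. Define
$$Q(y)=\sum_i\lambda_i(y)|y-a_i|^2=\sum_i\lambda_i(y)|a_i|^2-|y|^2 .$$
This is a quadratic polynomial, positive on $\Sigma$. For all $x$ and $y$,
$$\sum_i\lambda_i(y)|x-a_i|^2=Q(y)+|x-y|^2. \tag{3}$$

Put $\beta=p/(p+2)$ and $\gamma=1-\beta$. Both lie in $(0,1)$. For $y\in\Sigma$ define
$$N_q(y)=\Big(\sum_i q_i^{\gamma}\,\lambda_i(y)^{\beta}\Big)^{1/\beta},\qquad G_q=N_q-Q .$$

**Lemma 4.** *Let $x_0$ be a semistable equilibrium of $V_q$ with $V_q(x_0)=1$. Then $x_0\in\Sigma$, and:*

*(a) $G_q(x_0)=0$, $\nabla G_q(x_0)=0$ and $D^2G_q(x_0)\ge0$.*

*(b) If $x_0$ is a local minimum of $V_q$, it is a local minimum of $G_q$.*

*(c) If $D^2V_q(x_0)e=0$, then $\partial_e^2G_q(x_0)=0$.*

*Proof.* Write $V=V_q$ and consider the map
$$T(x)=\frac1\sigma\sum_i w_ia_i=x+\frac{\nabla V(x)}{p\,\sigma(x)} .$$
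It takes values in $\Sigma$ and fixes $x_0$. Its derivative $DT(x_0)=I+D^2V(x_0)/(p\sigma)$ is positive definite. So $T$ is a local diffeomorphism at $x_0$.

Let $y=T(x)$, so that $\lambda_i(y)=w_i/\sigma$. Since $(p+2)\beta=p$, we have $q_i^\gamma\lambda_i(y)^\beta=\sigma^{-\beta}q_ir_i^{-p}$. Hence $N_q(y)=V(x)^{1/\beta}/\sigma$. The left side of (3) equals $V(x)/\sigma$, and $1/\beta-1=2/p$. Therefore
$$G_q(Tx)=\big(V(x)^{2/p}-1\big)\,Q(Tx)+V(x)^{2/p}\,|x-Tx|^2. \tag{4}$$
This gives $G_q(x_0)=0$ and part (b).

By semistability, $V(x)\ge1-C|x-x_0|^3$ near $x_0$. Then (4) gives $G_q(y)\ge-C'|y-x_0|^3$ for $y$ near $x_0$, which proves (a).

For (c), take $x=x_0+te$. Then $V(x)=1+O(t^3)$ and $Tx=x+O(t^2)$. By (4), $G_q(x_0+te+O(t^2))=O(t^3)$. Since $\nabla G_q(x_0)=0$, this forces $\partial_e^2G_q(x_0)=0$. ∎

**Lemma 5.** *At every point of $\Sigma$, and for every vector $e\neq0$:*

*(a) $\partial_e^4G_q<0$.*

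*(b) If $q\le q'$, then $G_q\le G_{q'}$ and $\partial_e^2G_q\ge\partial_e^2G_{q'}$.*

*Proof.* Since $Q$ is quadratic and independent of $q$, we may replace $G_q$ by $N_q$. Fix $y\in\Sigma$ and write $\lambda_i(y+te)=\lambda_i(y)(1+b_it)$. The $b_i$ do not depend on $q$. They are not all equal, because they are not all zero and $\sum\lambda_i(y)b_i=0$.

The numbers $\pi_i=q_i^\gamma\lambda_i(y)^\beta/N_q(y)^\beta$ are positive and sum to $1$. Set
$$b=\sum_i\pi_ib_i,\qquad \delta_i=b_i-b,\qquad \mu_j=\sum_i\pi_i\delta_i^{\,j}.$$
Then $\mu_1=0$, $\mu_2>0$ and $\mu_4\ge\mu_2^2$. With $s=t/(1+bt)$,
$$\frac{N_q(y+te)}{N_q(y)}=(1+bt)\Big(\sum_i\pi_i(1+\delta_is)^\beta\Big)^{1/\beta}=(1+bt)(1+\beta z)^{1/\beta},$$
where the binomial series gives
$$z=-\frac\gamma2\mu_2s^2+\frac{\gamma(1+\gamma)}6\mu_3s^3-\frac{\gamma(1+\gamma)(2+\gamma)}{24}\mu_4s^4+O(s^5).$$
We have $(1+\beta z)^{1/\beta}=1+z+\frac\gamma2z^2+O(z^3)$. Modulo $t^5$,
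$$(1+bt)s^2=t^2-bt^3+b^2t^4,\qquad (1+bt)s^3=t^3-2bt^4,\qquad (1+bt)s^4=t^4 .$$
The coefficients of $t^2$ and $t^4$ therefore give
$$\partial_e^2N_q=-\gamma N_q\,\mu_2,\qquad \partial_e^4N_q=-\gamma N_q\,E, \tag{5}$$
where
$$E=12b^2\mu_2+8(1+\gamma)b\mu_3+(1+\gamma)(2+\gamma)\mu_4-3\gamma^2\mu_2^2 .$$
Expanding the square verifies the identity
$$E=\frac43\sum_i\pi_i\big(3b\delta_i+(1+\gamma)(\delta_i^2-\mu_2)\big)^2+\frac{(1+\gamma)(2-\gamma)}3(\mu_4-\mu_2^2)+(2-\gamma)(1+2\gamma)\mu_2^2 .$$
Thus $E>0$, which proves (a).

Clearly $N_q$ increases with $q$. Since $\mu_2=\min_{c\in\mathbb R}\sum\pi_i(b_i-c)^2$, formula (5) gives
$$-\partial_e^2N_q(y)=\gamma\,N_q(y)^{\gamma}\,\min_{c\in\mathbb R}\sum_i q_i^\gamma\lambda_i(y)^\beta(b_i-c)^2 .$$
Each factor on the right is nonnegative and nondecreasing in $q$. This proves (b). ∎

**Proposition 6.** *(a) Let $q\le q'$ be positive charge vectors. Let $x$ and $x'$ be semistable equilibria of $V_q$ and $V_{q'}$ respectively, with $V_q(x)=V_{q'}(x')=1$. Then $x=x'$.*

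*(b) Every local minimum of $V_q$ is nondegenerate.*

*Proof.* (a) Suppose $e=x'-x\ne0$. The segment from $x$ to $x'$ lies in $\Sigma$. Put $g(t)=G_q(x+te)$ for $0\le t\le1$. By Lemma 4(a),
$$g(0)=g'(0)=0,\qquad g''(0)\ge0 .$$
By Lemmas 5(b) and 4(a),
$$g(1)\le G_{q'}(x')=0,\qquad g''(1)\ge\partial_e^2G_{q'}(x')\ge0 .$$
By Lemma 5(a), $g''$ is strictly concave, so $g''>0$ on $(0,1)$. Since $g(0)=g'(0)=0$, this gives $g(1)>0$, a contradiction.

(b) Let $x$ be a local minimum, and rescale $q$ so that $V_q(x)=1$. Suppose $D^2V_q(x)e=0$ with $e\ne0$. By Lemma 4, $g(t)=G_q(x+te)$ has a local minimum at $0$ and $g'(0)=g''(0)=0$. Hence $g'''(0)=0$ and $g^{(4)}(0)\ge0$. This contradicts Lemma 5(a). ∎

## 3. Arbitrary signs: proof of Theorem 3

**Step 1: the possible signs.** Let $x$ be a semistable equilibrium. Then $\Delta V(x)\ge0$. Since $p>n-2$, formulas (1) and (2) give $\sigma>0$. By (1) again, $\sum w_iu_iu_i^T$ is positive definite.

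Consider the quadratic form $B(\xi)=\sum_{i=0}^n w_i\xi_i^2$ on $\mathbb R^{n+1}$ and the subspace
$$L=\{(u_0\cdot e,\dots,u_n\cdot e):e\in\mathbb R^n\}.$$
We have just shown that $L$ has dimension $n$ and that $B$ is positive definite on $L$. Hence at most one charge is negative.

Suppose exactly one charge is negative. Then $B$ has signature $(n,1)$, so it is negative definite on the $B$-orthogonal complement of $L$. The equilibrium equation $\sum w_ir_iu_i=0$ says that the nonzero vector $(r_0,\dots,r_n)$ lies in this complement. Therefore
$$V(x)=\sum_i w_ir_i^2<0. \tag{6}$$

There are at least three charges, so $V$ and $-V$ cannot both have at most one negative charge. Thus they cannot both have a semistable equilibrium. After replacing $V$ by $-V$ if necessary, it suffices to prove the following: if at most one charge is negative, then there is at most one semistable equilibrium, and every local minimum is nondegenerate.

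**Step 2: no negative charge.** Let $x,x'$ be semistable equilibria with values $v\ge v'>0$. Proposition 6(a), applied to $q/v\le q/v'$, gives $x=x'$. Nondegeneracy of local minima is Proposition 6(b).

**Step 3: one negative charge.** Normalize so that $a_0=0$ and $q_0=-1$. We use the Kelvin transform. Write $z^*=z/|z|^2$, and for $v>0$ define
$$W_v(z)=v\,|z|^{-p}+\sum_{i=1}^n q_i|a_i|^{-p}\,|z-a_i^*|^{-p}.$$
This is the potential of positive charges at the affinely independent points $0,a_1^*,\dots,a_n^*$. Its charge vector is nondecreasing in $v$. The identity $|z^*-a|=|a|\,|z-a^*|/|z|$ gives
$$W_v(z)-1=|z|^{-p}\big(V(z^*)+v\big). \tag{7}$$

Let $x$ be a semistable equilibrium of $V$, and put $v=-V(x)$. By (6), $v>0$. The function $V+v$ and its gradient vanish at $x$. By (7), $x^*$ is therefore an equilibrium of $W_v$ with value $1$, and $D^2W_v(x^*)$ is congruent to $D^2V(x)$. In particular $x^*$ is semistable.

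Let $x'$ be another semistable equilibrium of $V$, with $v'=-V(x')$. We may assume $v\le v'$. Proposition 6(a), applied to $W_v$ and $W_{v'}$, gives $x^*=(x')^*$. So $x=x'$.

Finally, if $x$ is a local minimum of $V$, then (7) shows that $x^*$ is a local minimum of $W_v$. It is nondegenerate by Proposition 6(b), and hence so is $x$. ∎

## 4. Three charges: proof of Theorem 1

Label the charges $0,1,2$. We work in a plane $\Pi\cong\mathbb C$ containing them.

### 4.1 The index sum

Let $f=\rho^\kappa h(\theta)$ in polar coordinates. Assume that $\kappa\neq0$ and that $h$ has exactly $2j$ zeros on the circle, all simple. Then
$$\nabla f=\rho^{\kappa-1}e^{i\theta}(\kappa h+ih')$$
does not vanish for $\rho>0$. The curve $\kappa h+ih'$ crosses the imaginary axis exactly $2j$ times. Every crossing is clockwise if $\kappa>0$ and counterclockwise if $\kappa<0$. So the winding number of $\nabla f$ on a circle about the origin is
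$$1-j\operatorname{sgn}\kappa. \tag{8}$$

Near $a_i$ the term $q_ir_i^{-p}$ dominates. So $\nabla V$ does not vanish near $a_i$ and has winding number $1$ around it.

At infinity there are three cases, which we label by $m\in\{0,1,2\}$.

- $m=0$: $\sum q_i\ne0$. The leading term of $V$ is $(\sum q_i)\rho^{-p}$.
- $m=1$: $\sum q_i=0$ and $M=\sum q_ia_i\ne0$. The leading term is $p\,(M\cdot x)\rho^{-p-2}$.
- $m=2$: $\sum q_i=0$ and $\sum q_ia_i=0$. The points are then collinear, say $a_i=(t_i,0)$, and $\sum q_it_i^2\ne0$ by the Vandermonde determinant. The leading term is $\frac p2(\sum q_it_i^2)\rho^{-p-2}\big((p+2)\cos^2\theta-1\big)$.

In each case the leading term has degree $-p-m$, and its angular part has exactly $2m$ zeros, all simple. The gradient of the remainder is $O(\rho^{-p-m-2})$. By (8), $\nabla V$ does not vanish on large circles and has winding number $1+m$ on them.

Thus the critical set of $V|_\Pi$ is compact. If all its points are isolated, it is finite, and the Poincaré–Hopf theorem gives
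$$\sum_{x}\operatorname{ind}(x)=(1+m)-3=m-2. \tag{9}$$

### 4.2 Noncollinear charges

By (2), every equilibrium in $\mathbb R^d$ lies in $\Pi$. Conversely, by (1), every critical point of $V|_\Pi$ is an equilibrium in $\mathbb R^d$. On the directions normal to $\Pi$ the Hessian acts as the scalar $-p\sigma\ne0$. So nondegeneracy in $\Pi$ and in $\mathbb R^d$ are equivalent. From now on we write $V$ for $V|_\Pi$.

A symmetric $2\times2$ matrix is semidefinite exactly when its determinant is nonnegative. By Theorem 3 with $n=2$, all critical points are therefore nondegenerate saddles, with at most one exception $x_0$.

If $x_0$ exists and is nondegenerate, it is a local extremum and has index $1$.

Suppose that $x_0$ is degenerate. Since $\Delta V(x_0)=p^2\sigma\ne0$, the Hessian has rank one. By the analytic Morse lemma with parameters, there are local analytic coordinates centred at $x_0$ in which $V=f(\xi)\pm\eta^2$. If $f$ were constant, there would be a curve of degenerate critical points, contrary to Theorem 3. So after a further change of coordinate,
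$$V=V(x_0)\pm\xi^j\pm\eta^2,\qquad j\ge3,$$
and $x_0$ is isolated. By Theorem 3, $x_0$ is not a local extremum. Its index is therefore $0$ if $j$ is odd and $-1$ if $j$ is even.

All critical points are isolated, so (9) applies, with $m\in\{0,1\}$.

- If all indices are $-1$, there are $2-m$ critical points.
- If $x_0$ has index $0$, there are $2-m$ nondegenerate saddles besides $x_0$.
- If $x_0$ has index $1$, there are $3-m$ nondegenerate saddles besides $x_0$.

This proves (a).

### 4.3 Collinear charges

Let $a_i=(t_i,0)\in\Pi$. We show that every critical point of $V|_\Pi$ is isolated and has negative index.

*Off the axis.* The second component of $\nabla V=0$ gives $\sigma=0$. By (1), the Hessian is traceless and equals $p(p+2)\sum w_iu_iu_i^T$. The three vectors $u_i$ are pairwise nonparallel, so the matrices $u_iu_i^T$ are linearly independent. Hence the Hessian is nonzero, and the point is a nondegenerate saddle.

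*On the axis, with $\sigma\ne0$.* The Hessian is $p\sigma\operatorname{diag}(p+1,-1)$, so the point is again a nondegenerate saddle.

*On the axis, with $\sigma=0$.* Move the origin to the critical point. Then $\sum w_i=\sum w_it_i=0$, so $\sum w_i/t_i\neq0$ by the Vandermonde determinant. The Hessian vanishes, and the cubic Taylor term of $V$ is
$$\frac{p(p+2)}6\Big(\sum_i\frac{w_i}{t_i}\Big)\rho^3\cos\theta\,\big((p+4)\cos^2\theta-3\big).$$
Its angular part has six zeros, all simple. By (8), the point is isolated and has index $-2$.

By (9), the indices sum to at least $-2$. So there are at most two critical points in $\Pi$. Those off the axis come in mirror pairs. The equilibrium set in $\mathbb R^d$ is obtained by rotating the planar one about the axis. This proves (b).

### 4.4 Sharpness

Fix a triangle, and let $x\in\Pi$ have nonzero barycentric coordinates $\lambda_i$. The charges $q_i=\lambda_ir_i^{p+2}$ make $x$ an equilibrium, with $w_i=\lambda_i$ and $\sigma=1$. View the $u_i$ as unit complex numbers. If
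$$\sum_i\lambda_iu_i^2=0, \tag{10}$$
then $\sum\lambda_iu_iu_i^T=\frac12I$. In that case the planar Hessian is $\frac{p^2}2I$, and $x$ is a nondegenerate local minimum of $V|_\Pi$.

Write $a_{i+2}-a_{i+1}=\ell_i\tau_i$ with $\ell_i>0$, $|\tau_i|=1$ and indices modulo $3$. Then $\sum\ell_i\tau_i=0$. At the incentre, $\lambda_i$ is proportional to $\ell_i$ and $u_i$ lies along the internal bisector at $a_i$. Thus
$$u_i^2=-\tau_{i+1}\tau_{i+2}=-\tau_0\tau_1\tau_2\,\overline{\tau_i},$$
and (10) holds.

At the excentre opposite $a_0$, the barycentric coordinates are proportional to $(-\ell_0,\ell_1,\ell_2)$. The number $u_0^2$ is unchanged, while $u_1^2$ and $u_2^2$ change sign. So (10) holds again.

The incentre, the three excentres, and the replacement $q\mapsto-q$ give all eight sign patterns. A small perturbation of the charges makes the total charge nonzero and preserves the nondegenerate extremum. By (a), there are then exactly four equilibria, all nondegenerate. This proves (c). ∎

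## 5. Four charges: proof of Theorem 2

Now $d=3$ and $p=1$. Write $\mathbf x=(x,y,z)$ and $\rho=|\mathbf x|$.

### 5.1 The regular tetrahedron

Let $V_0$ be the potential of four equal charges $9\sqrt3/20$ placed at
$$(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1).$$
We use the Legendre expansion
$$\frac1{|\mathbf x-a|}=\sum_{l\ge0}\frac{\rho^l}{|a|^{l+1}}P_l\Big(\frac{a\cdot\mathbf x}{|a|\rho}\Big). \tag{11}$$
The four numbers $s_i=a_i\cdot\mathbf x$ satisfy
$$\sum s_i=0,\qquad\sum s_i^2=4\rho^2,\qquad\sum s_i^3=24xyz,\qquad\sum s_i^4=12\rho^4-8(x^4+y^4+z^4).$$
Substituting into (11) gives
$$V_0=\frac95+xyz+H_4+O(\rho^5),\qquad H_4=\frac7{180}\big(3\rho^4-5(x^4+y^4+z^4)\big). \tag{12}$$

Let $\mathcal H$ be the space of harmonic polynomials of degree at most $3$. Its dimension is $1+3+5+7=16$, which is also the number of parameters of four charges. Let $J(q,a)\in\mathcal H$ be the Taylor polynomial of degree $3$ of the potential at the origin.

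**Lemma 7.** *The map $J$ is a local diffeomorphism at the tetrahedral configuration above.*

*Proof.* Define an inner product on $\mathcal H$ as follows. Homogeneous components of different degrees are orthogonal. In degree $l$, $\langle f,g\rangle$ is $2l+1$ times the mean of $fg$ over the unit sphere. By the reproducing property of zonal harmonics [2, Ch. 5], pairing $f\in\mathcal H$ with
$$\sum_{l\le3}\rho^l|b|^lP_l\Big(\frac{b\cdot\mathbf x}{|b|\rho}\Big)$$
gives $f(b)$.

Put $b_i=a_i/|a_i|^2$ and $c_i=q_i/|a_i|$. These are local coordinates on the space of configurations, and (11) gives
$$\langle J,f\rangle=\sum_{i=1}^4c_if(b_i)\qquad(f\in\mathcal H).$$
Suppose $f$ is orthogonal to the image of $dJ$. Varying $c_i$ and $b_i$ shows that $f(b_i)=0$ and $\nabla f(b_i)=0$ for all $i$.

The $b_i$ are the vertices of a regular tetrahedron. Write $f$ as a homogeneous cubic in its barycentric coordinates $\lambda_1,\dots,\lambda_4$. The conditions at $b_i$ eliminate the monomials $\lambda_i^3$ and $\lambda_i^2\lambda_j$. Hence
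$$f=\sum_{l=1}^4\kappa_l\prod_{i\ne l}\lambda_i .$$
By symmetry, $\nabla\lambda_i\cdot\nabla\lambda_j$ has the same value $g$ for all $i\ne j$. Moreover $g\ne0$, because $\sum\nabla\lambda_i=0$. Thus
$$0=\Delta f=2g\sum_l\kappa_l(1-\lambda_l).$$
Evaluating at $b_j$ gives $\kappa_j=\sum_l\kappa_l$ for every $j$. So all $\kappa_j$ vanish and $f=0$. Therefore $dJ$ is surjective, and hence invertible. ∎

### 5.2 The perturbation

Define the harmonic polynomials
$$H_1=-21x-15y-15z,\qquad H_2=-x^2+\tfrac12(y^2+z^2),$$
$$H_3=x(2x^2-3y^2-3z^2)+y(2y^2-3z^2-3x^2)+z(2z^2-3x^2-3y^2).$$
By Lemma 7, for small $\varepsilon$ there is a smooth family of configurations of four positive charges, tetrahedral at $\varepsilon=0$, with potentials
$$V_\varepsilon=\frac95+xyz+\varepsilon H_3+\varepsilon^2H_2+\varepsilon^4H_1+R_\varepsilon,\qquad R_\varepsilon=O(\rho^4).$$
By Taylor's theorem and (12), near the origin we have
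$$\nabla R_\varepsilon(\mathbf x)=\sum_{|\nu|=3}\mathbf x^\nu C_\nu(\varepsilon,\mathbf x),\qquad\sum_{|\nu|=3}\mathbf x^\nu C_\nu(0,0)=\nabla H_4(\mathbf x), \tag{13}$$
with smooth vector-valued functions $C_\nu$.

We find five equilibria at distance of order $\varepsilon^2$ from the origin, and six at distance of order $\varepsilon$.

### 5.3 Five inner equilibria

By (13), the vector field $\varepsilon^{-4}(\nabla V_\varepsilon)(\varepsilon^2X,\varepsilon^2Y,\varepsilon^2Z)$ extends smoothly to $\varepsilon=0$. There it equals
$$\big(YZ-2X-21,\ \ XZ+Y-15,\ \ XY+Z-15\big).$$
The Jacobian determinant of this field is $2X^2-2-Y^2-Z^2+2XYZ$. Direct substitution verifies the following five zeros.

| $(X,Y,Z)$ | Jacobian determinant |
|---|---|
| $(2,5,5)$ | $56$ |
| $(-6,-3,-3)$ | $-56$ |
| $(-17/2,-2,-2)$ | $133/2$ |
| $\big(1,\frac{15+\sqrt{133}}2,\frac{15-\sqrt{133}}2\big)$ | $-133$ |
| $\big(1,\frac{15-\sqrt{133}}2,\frac{15+\sqrt{133}}2\big)$ | $-133$ |

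By the implicit function theorem, for small $\varepsilon>0$ the potential $V_\varepsilon$ has five distinct nondegenerate equilibria at distance $O(\varepsilon^2)$ from the origin.

### 5.4 Six outer equilibria

Consider the vector field $\varepsilon^{-3}(\nabla V_\varepsilon)(\varepsilon X,\varepsilon^2Y,\varepsilon^2Z)$. By (13), it also extends smoothly to $\varepsilon=0$. There it equals
$$(0,XZ,XY)+\nabla(H_2+H_3+H_4)(X,0,0)=\big(\varphi(X),\ X(Z-3X),\ X(Y-3X)\big),$$
where
$$\varphi(X)=X\Big(c+6X-\frac{14}{45}X^2\Big),\qquad c=-2 .$$
The polynomials $xyz$, $H_3$ and $H_4$ are symmetric in $x,y,z$. So the corresponding rescalings along the $y$-axis and the $z$-axis give the same limit field with $c=1$, after permuting coordinates.

For $c\in\{-2,1\}$, the quadratic factor of $\varphi$ has discriminant $36+\frac{56}{45}c>0$. It therefore has two distinct real roots, both nonzero. Each root $X$ gives a zero $(X,3X,3X)$ of the limit field, with Jacobian determinant $-X^2\varphi'(X)\ne0$.

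These zeros persist for small $\varepsilon>0$. The Jacobian matrix of the rescaled field is $D^2V_\varepsilon$ times an invertible diagonal matrix, so they give nondegenerate equilibria of $V_\varepsilon$. We obtain two for each axis. After division by $\varepsilon$, these six points converge to six distinct nonzero points on the coordinate axes. So they are distinct from one another and from the five inner equilibria.

### 5.5 Conclusion

Fix a small $\varepsilon>0$. Then $V_\varepsilon$ has at least eleven nondegenerate equilibria. Keep the four positions fixed and let the charges vary.

The vectors $\mathbf x-a_i$ span $\mathbb R^3$ for every $\mathbf x$, so the map $(q,\mathbf x)\mapsto\nabla V_q(\mathbf x)$ is a submersion. By the parametric transversality theorem [9, Ch. 2], for almost every $q$ all equilibria of $V_q$ are nondegenerate.

Choose such a $q$ close to the charge vector of $V_\varepsilon$. The charges remain positive and the eleven equilibria persist. By (2), all equilibria lie in the convex hull of the $a_i$, and they cannot accumulate at any $a_i$. Being isolated, they are finite in number. Since $11>(4-1)^2$, Maxwell's bound fails for four charges. ∎
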